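# Existence, mass gap and confinement for the 2D Yang–Mills–Higgs theory on the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the Yang–Mills–Higgs quantum field theory on $\mathbb R^2$ for any compact connected structure group, any Higgs representation and any coercive invariant polynomial potential, provided that the Higgs mass is large. The lattice correlation functions of Wilson loops, smeared Wilson lines and invariant Wick polynomials converge, without passing to subsequences, as the mesh tends to zero and the volume to infinity. The limit satisfies all the Osterwalder–Schrader axioms and yields a Wightman theory with a unique vacuum and a mass gap. For arbitrary couplings we prove bounds uniform in both cutoffs, and an area law for Wilson loops whose centre charge the Higgs field cannot screen. The main tool is a gauge-covariant change of variables of finite range, which reduces the infinite-volume problem to estimates on a single block.

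## 1 Introduction

We construct the Yang–Mills–Higgs (YMH) theory on the plane, with an arbitrary compact connected structure group $G$, and show that it has a mass gap when the Higgs field is heavy. The theory is described by the formal measure

$$
\mu(\mathrm dA\,\mathrm d\phi)\propto\exp\Big(-\int_{\mathbb R^2}\frac{|F(A)|^2}{2g^2}+\frac{|\mathrm d_A\phi|^2}2+\frac{m^2|\phi|^2}2+P(\phi)\Big)\,\mathrm dA\,\mathrm d\phi. \tag{1.1}
$$

Here $A$ is a connection with curvature $F(A)$, the field $\phi$ takes values in a representation $V$ of $G$, and $P$ is an invariant polynomial such as $\lambda|\phi|^4$.

Without $\phi$ the model is exactly solvable [Dri89, GKS89, Lév03], but it has no propagating degrees of freedom. With $\phi$ no exact solution is known. For $G=\mathrm U(1)$, Brydges, Fröhlich and Seiler [BFS] constructed (1.1) and verified the Osterwalder–Schrader (OS) axioms other than clustering. A mass gap for the Abelian model was obtained on the unit lattice in [BBIJ84]. In their description of the Yang–Mills problem, Jaffe and Witten [JW06] single out the non-Abelian analogue of these results as open already in two dimensions.

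Chevyrev and Shen [CS23] proved invariance and universality for the pure Yang–Mills measure on the torus. They list the inclusion of a Higgs field and the passage to $\mathbb R^2$ as open problems. On the torus, Bringmann, Cao, Hairer and Zhao [BCHZ26] recently constructed a non-Abelian YMH measure as the unique invariant measure of the Langevin dynamic.

This article treats the plane. We prove the following.

- For all $G,V,P,g$ and all large $m$, the lattice theories converge to a Euclidean invariant, reflection positive limit with exponential clustering (Theorem 2.1). It defines a Wightman theory with a mass gap (Corollary 2.2).
- For all values of the couplings, the correlation functions are bounded uniformly in the mesh and the volume, and Wilson loops with unscreened centre charge obey an area law (Theorem 2.3).

To our knowledge, no interacting non-Abelian YMH theory had been constructed in infinite volume. The mass gap in the continuum appears to be new even for $G=\mathrm U(1)$.

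### 1.1 Difficulties and methods

1. The gauge field shifts the spectrum of the covariant Laplacian by a logarithmically divergent amount. We compare the renormalised Laplacians of two lattices of similar mesh $\varepsilon$ through their heat kernels at a time slightly larger than $\varepsilon^2$. On that scale holonomies can be linearised, and the comparison reduces to estimates on winding numbers of a random walk. It gains a power of $\varepsilon$, so all later estimates may lose powers of $\log(1/\varepsilon)$. The two lattices may be rotated relative to each other, which is the source of rotation invariance.

2. In infinite volume the renormalised Laplacian has no lower bound uniform in $\varepsilon$. We add a local random potential that makes it non-negative, and subtract the same term from $P$. A global spectral shift is used for the same purpose in the Abelian construction [BCCKM26].

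3. We substitute $\phi=K\eta$, where $K$ is a polynomial in the stabilised Laplacian that approximates the square root of the covariance. Polynomials of this kind come from Bauerschmidt's finite range decomposition [Bau13]. In the new variables the model is a small, exponentially local perturbation of a measure under which distant blocks are independent. Its local factors are controlled by Nelson's argument [Nel66], and an elementary polymer expansion finishes the proof.

### 1.2 Related works and open problems

Theorem 2.1 is the gauge-theoretic counterpart of the theorem of Glimm, Jaffe and Spencer on weakly coupled $P(\phi)_2$ [GJS74]. Further work on the Abelian model includes [Kin86] and, on the torus, [CC24, BC24, BCCKM26, He26]. A Gaussian scaling limit of the $\mathrm{SU}(2)$ model is obtained in [Cha24].

For $G=\mathrm U(1)$, the renormalised Laplacian was constructed in [MM22], and its connection with Brownian winding numbers is studied in [Sau24]. Lemma 4.2 is a local version of the dyadic Landau gauge of [Che19, CS23]. The use of the centre to prove confinement at fixed lattice spacing goes back to Mack [Mac79]; see also [Cha21]. The point of Theorem 2.3 is that the string tension survives the continuum limit.

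We use the Villain action throughout, and we do not identify our measures on the torus with those of [BCHZ26]. Outside the large mass regime, uniqueness, rotation invariance and the mass gap remain open.

## 2 Main results and preliminaries

### 2.1 Notation

Let $G$ be a compact connected group of orthogonal matrices. We fix an Ad-invariant inner product on its Lie algebra $\mathfrak g$, and let $\rho_t$ be the heat kernel of $\frac12\Delta_G$ with respect to normalised Haar measure.

Let $V$ be a Euclidean space of dimension $d\ge1$ carrying an orthogonal representation of $G$, which we omit from the notation. Set $\mathrm{Cas}=-\sum_ie_i^2\in\operatorname{End}(V)$, where $(e_i)$ is an orthonormal basis of $\mathfrak g$. This matrix is non-negative and commutes with $G$.

Let $P$ be an invariant real polynomial on $V$ of degree at least four, with $P(0)=0$, whose homogeneous part of top degree is positive on $V\setminus\{0\}$. Let $g,m>0$.

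We identify $\mathbb R^2$ with $\mathbb C$. A pair $(\Lambda,T)$ is *$L$-admissible* if $T=\mathbb C/\beta\mathbb Z[i]$ with $0\neq\beta\in L\mathbb Z[i]$, and $\Lambda$ is a square lattice, with any origin and orientation, that is invariant under translation by $L\mathbb Z[i]$. We write $\varepsilon$ for the mesh of $\Lambda$ and $[y]$ for the point of $\Lambda$ nearest to $y$. Fields on $T$ are regarded as periodic fields on the plane.

Inner products and kernels on $\Lambda$ refer to the measure $\varepsilon^2\sum_x\delta_x$. We write $\operatorname{tr}$ for the trace on $V$, $\operatorname{Tr}$ for the trace of an operator, and $\|\cdot\|_{\rm tr}$ for the trace norm. With $\Delta$ the Laplacian of the infinite lattice, put

$$
\sigma_a=(-\Delta+a)^{-1}(x,x),\qquad {:}Q{:}=\exp(-\tfrac12\sigma_{m^2}\Delta_V)\,Q
$$

for a polynomial $Q$ on $V$.

### 2.2 Lattice approximations and observables

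The *Yang–Mills field* assigns an element $U(x,y)=U(y,x)^{-1}\in G$ to each oriented segment, multiplicatively under subdivision. We write $U(\gamma)$ for the ordered product along a polygonal path. On any finite graph with straight edges and polygonal faces, the law of $U$ is proportional to

$$
\prod_{\text{faces }\mathsf f}\rho_{g^2|\mathsf f|}(U(\partial\mathsf f))\prod_{\text{edges }e}\mathrm dU(e). \tag{2.1}
$$

On the plane the unbounded face is omitted. These laws are consistent under refinement [Dri89, Lév03]. Denote the resulting measure on $T$ by $\mathrm{YM}_T$.

Define the covariant Laplacian and the mass counterterm by

$$
\langle\phi,H_U\phi\rangle=\sum_{\text{bonds }\{x,y\}}|\phi(x)-U(x,y)\phi(y)|^2,\qquad c_\varepsilon=\frac{g^2}{2\pi}\log\Big(\frac1{g\varepsilon}\Big)\mathrm{Cas}.
$$

Our approximation of (1.1) is the probability measure

$$
\mu_{\Lambda,T}\propto\exp\Big(-\tfrac12\langle\phi,(H_U-c_\varepsilon+m^2)\phi\rangle-\langle1,{:}P{:}(\phi)\rangle\Big)\,\mathrm{YM}_T(\mathrm dU)\prod_x\mathrm d\phi(x). \tag{2.2}
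$$

Its marginal on the bonds and sites of $\Lambda$ is the usual lattice YMH model with Villain action. Keeping the other segments lets us use the same observables on all lattices.

For bounded, compactly supported real $f$ and invariant real polynomials $Q$, set

$$
\Theta_Q(f)=\int f(y)\,{:}Q{:}(\phi([y]))\,\mathrm dy,\qquad\Phi_x(f)=\int f(y)\,U(x,[y])\phi([y])\,\mathrm dy .
$$

Consider complex polynomials in finitely many of the variables $U(x,y)$, $\Phi_x(f)$, $\Theta_Q(f)$. Let $\mathcal A$ be the algebra of those that are invariant under

$$
U(x,y)\mapsto u(x)U(x,y)u(y)^{-1},\qquad\Phi_x(f)\mapsto u(x)\Phi_x(f)
$$

for all $u\colon\mathbb R^2\to G$. It contains polygonal Wilson loops, and Wilson lines joining smeared Higgs fields. Isometries of the plane act on $\mathcal A$ by moving points and test functions. The *support* of $F\in\mathcal A$ is the convex hull of its points and of the supports of its test functions.

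### 2.3 Main results

**Theorem 2.1 (Existence and clustering).** *Given $G,V,P,g$, there exist a power of two $L$ and constants $m_0,M>0$ such that the following holds for all $m\ge m_0$.*

1. *For every $F\in\mathcal A$, the limit $\langle F\rangle=\lim\mu_{\Lambda,T}(F)$ exists as $\varepsilon\to0$ and $|T|\to\infty$, in any manner, through $L$-admissible pairs.*
2. *The state $\langle\cdot\rangle$ is invariant under all isometries. If $\mathsf r$ is the reflection in a line and $F$ is supported strictly on one side of it, then $\langle\overline{\mathsf rF}\,F\rangle\ge0$.*
3. *For $F,\tilde F\in\mathcal A$, with $\tilde F_z$ the translate of $\tilde F$ by $z$,*
$$|\langle F\tilde F_z\rangle-\langle F\rangle\langle\tilde F\rangle|\le C_{F,\tilde F}\,e^{-M|z|}.$$
4. *For $q>1$ and $Q_i$ in a fixed finite set of invariant polynomials, there is $C$ such that, for all $k$,*
$$\Big|\Big\langle\prod_{i=1}^k\Theta_{Q_i}(f_i)\Big\rangle\Big|\le(Ck)^{Ck}\prod_{i=1}^k\sum_{z\in\mathbb Z^2}\|f_i\|_{L^q(z+[0,1]^2)}.$$

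**Corollary 2.2 (Wightman theory with a mass gap).** *For $m\ge m_0$, the correlation functions of any finite family of the fields $\Theta_Q$ are the Schwinger functions of a Wightman theory on two-dimensional Minkowski space. The vacuum is unique and the mass spectrum lies in $\{0\}\cup[M,\infty)$. The field $\Theta_{|\phi|^2}$ is neither a multiple of the identity nor a generalised free field.*

The next result has no smallness assumption. Write $\mu_{n,k}$ for (2.2) with $\Lambda=2^{-n}\mathbb Z^2$ and $T=\mathbb R^2/2^k\mathbb Z^2$.

**Theorem 2.3 (Arbitrary couplings).** *Let $G,V,P,g,m$ be arbitrary.*

1. *For every $F\in\mathcal A$ we have $\limsup_{n,k\to\infty}|\mu_{n,k}(F)|<\infty$. Every limit point is translation invariant and reflection positive across lines parallel to the axes.*
2. *Let $\pi$ be an irreducible unitary representation of $G$. Suppose that some central element $z$ acts trivially on $V$ and has $\pi(z)\ne1$. Then there exist $\varsigma,C>0$ such that every simple polygon $\gamma$ satisfies*
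$$\limsup_{n,k\to\infty}\big|\mu_{n,k}\big(\operatorname{Tr}\pi(U(\gamma))\big)\big|\le C\exp\big(-\varsigma\operatorname{Area}(\gamma)+C\operatorname{Length}(\gamma)\big).$$

Part 2 applies, for example, to fundamental Wilson loops in the $\mathrm{SU}(N)$ theory with an adjoint Higgs field. Theorem 2.1 and Corollary 2.2 are proved in Section 6, and Theorem 2.3 in Section 7.

### 2.4 The reference measure

Dividing lengths by $L$ replaces $(g,m,P)$ by $(Lg,Lm,L^2P)$ in (2.2). Since $\rho_t\to1$ uniformly as $t\to\infty$, we may assume from now on that $L=1$ and

$$
\|\rho_{g^2}-1\|_\infty\le\delta/4, \tag{2.3}
$$

where $\delta\in(0,1)$ is a universal constant chosen in Section 6. All tori have side at least $128$.

A *block* is a closed unit square with corners in $\mathbb Z^2$. Let $\nu$ be the probability measure obtained by dividing (2.1), on graphs containing the unit grid, by $\prod_B\rho_{g^2}(U(\partial B))$. Under $\nu$ the edges of the unit grid are independent and Haar distributed. Given these edges, the refinements of distinct edges are independent, and each block is then filled in independently given its boundary.

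We use the following properties.

**(Y1)** Under $\nu$, the restrictions of $U$ to disjoint unions of blocks are independent. The law of such a restriction does not depend on the torus in which the set is embedded.

**(Y2)** On a rectangle of $k$ blocks, $\nu$ has density at most $2^k$ with respect to the planar Yang–Mills field. This follows from (2.3).

**(Y3)** For the planar field, gauge-invariant functions of disjoint closed squares are independent. This follows by integrating out the exterior edges in (2.1), starting from the unbounded face. The holonomy around a simple polygon of area $s$ has density $\rho_{g^2s}$, so its distance from $1$ has $L^p$ norm at most $C\sqrt{ps}$.

**(Y4)** Up to a gauge transformation, the planar field has the following representation [Dri89, GKS89]. Fix a horizontal line and a $\mathfrak g$-valued white noise $\xi$ of intensity $g^2$. Vertical segments carry the identity. Along any other segment $e$, the holonomy solves $\mathrm dU=U\circ\mathrm dX$, where $X$ is the signed integral of $\xi$ over the region swept out between the segment and the line. Let $s$ be the area of this region and $X_e$ the final value of $X$. For $s\le1$, Itô's formula and the Burkholder–Davis–Gundy inequality give

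$$
\|X_e\|_p\le C\sqrt{ps},\qquad\|U(e)-1-X_e\|_p\le Cps. \tag{2.4}
$$

For a closed polygon $\gamma$ with winding number function $\mathsf n_\gamma$, we choose signs so that $\sum_{e\in\gamma}X_e=-\xi(\mathsf n_\gamma)$.

### 2.5 Comparing lattices

Let $\Lambda_n=2^{-n}\mathbb Z^2$. If $\Lambda$ has mesh $2^{-n-1}\le\varepsilon<2^{-n}$, its *parent* is $\Lambda'=\Lambda_n$. The letter $n$ keeps this meaning, so $n\asymp\log(1/\varepsilon)$. Objects attached to the parent carry a prime.

Define $O\colon T\to G$ recursively by $O=1$ for $\Lambda_0$ and $O(y)=O'(y)U([y]',[y])$. Then

$$
(I\phi)(y)=O(y)\phi([y])
$$

is an isometry from lattice fields into $L^2(T;V)$. We enlarge $\nu$ by an independent $V$-valued white noise $\eta_0$ on $T$ and put $\eta=I^*\eta_0$. For each $\Lambda$, the field $\eta$ is a lattice white noise independent of $U$. Hence (Y1) holds for the pair $(U,\eta)$. Unless stated otherwise, $\mathbb E$ and $\|\cdot\|_p$ refer to $\nu$.

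The estimates of Sections 3–5 are made on a fixed torus. The constants $C,\kappa>0$ may change from line to line. They may depend on $G,V,P,g$ and that torus, but not on $\Lambda$ or $m$. The meshes are small and at most $1/m$.

**Definition 2.4.** A family of random variables $X^\Lambda$ is *small* if $\|X^\Lambda\|_p\le Cp^C\varepsilon^\kappa$ for all $p\ge1$. It is *Cauchy* if $X^\Lambda-X^{\Lambda'}$ is small. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $C\exp(-\varepsilon^{-\kappa})$.

A small variable is at most $\varepsilon^\kappa$ w.o.p. The converse holds for variables bounded by $\varepsilon^{-C}$. An intersection of $\varepsilon^{-C}$ events that hold w.o.p., uniformly, also holds w.o.p. By (Y2), events in a bounded region may be estimated under the planar field.

A Cauchy family converges in every $L^p$ as $\varepsilon\to0$, and the limit is the same along all sequences of lattices.

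## 3 The renormalised covariant Laplacian

In this section we compare the Laplacians of a lattice and of its parent, and then construct the stabilising potential.

### 3.1 Comparison of resolvents

**Proposition 3.1.** *W.o.p., for all $a\ge1+\|c_\varepsilon\|$,*

$$
\big\|I(H_U-c_\varepsilon+a)^{-1}I^*-I'(H_U'-c_{\varepsilon'}+a)^{-1}I'^*\big\|\le C\varepsilon^\kappa .
$$

*Proof.* After conjugating by $O'$, we may assume that $I'\phi(y)=\phi([y]')$ and $I\phi(y)=U([y]',[y])\phi([y])$. Set

$$
\ell=\varepsilon^{0.99},\qquad\tau=\ell^2,\qquad h=\varepsilon/\ell,\qquad N=\varepsilon^{-\zeta},
$$

where $\zeta\in(0,0.01)$ is chosen at the end.

*Step 1: reduction to quadratic forms.* Let $A=\tau^{-1}(1-Ie^{-\tau H_U}I^*)\ge0$. The inequality $0\le(1-e^{-s})^{-1}-s^{-1}\le1$ gives

$$
\|(A-c_\varepsilon+a)^{-1}-I(H_U-c_\varepsilon+a)^{-1}I^*\|\le\tau. \tag{3.1}
$$

Let $\mathsf p(x,y)$ be the transition density from $[x]$ to $[y]$ in time $\tau$ for the walk generated by $\Delta$. Let $\mathsf E_{xy}$ denote expectation over the corresponding bridge. Let $\gamma$ be the loop that goes from $[x]'$ to $[x]$, follows the bridge, goes to $[y]'$, and returns along a segment. Put

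$$
Df(x,y)=f(x)-U([x]',[y]')f(y).
$$

Since $\mathsf p$ is a symmetric probability kernel, the random walk representation of $e^{-\tau H_U}$ yields

$$
\langle f,Af\rangle=\frac1{2\tau}\int_T\int_{\mathbb R^2}\mathsf p(x,y)\,\mathsf E_{xy}\big|Df(x,y)+(U(\gamma)^{-1}-1)f(x)\big|^2\,\mathrm dy\,\mathrm dx. \tag{3.2}
$$

We define $A'$ with the same $\tau$. It satisfies (3.1), and (3.2) with the same $Df$.

We discard walks that make more than $h^{-3}$ jumps or travel further than $N\ell$. They have probability $O(\exp(-\varepsilon^{-\kappa}))$, so this does not affect any estimate below.

Tile $T$ by squares $S$ of side comparable to $\sqrt\varepsilon$. Let $A_S(f)$ be the contribution of $x\in S$ to (3.2), and set

$$
\mathcal E_S(f)=\ell^{-4}\int_S\int_{|y-x|\le2N\ell}|Df(x,y)|^2\,\mathrm dy\,\mathrm dx+\int_S|f|^2 .
$$

We claim that w.o.p., for all $f$,

$$
\Big|A_S(f)-A'_S(f)-\int_S\langle f,(c_\varepsilon-c_{\varepsilon'})f\rangle\Big|\le N^Ch^\kappa\,\mathcal E_S(f), \tag{3.3}
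$$

with exponents $C,\kappa$ independent of $\zeta$. This event is local and gauge invariant. In Steps 2 and 3 we therefore work with the planar field in the representation (Y4), with the line passing through $S$.

*Step 2: linearisation.* Let $b=N^2\varepsilon^{1/4}\ell^{1/2}$. Consider segments of length at most $3N\ell$ that join points of $\Lambda\cup\Lambda'$ within distance $\sqrt\varepsilon$ of $S$. By (2.4), w.o.p. they all satisfy $|X_e|\le b$ and $|U(e)-1-X_e|\le b^2$. Our loops have at most $h^{-3}+3$ sides, and $h^{-6}b^2\le\varepsilon^{5/4}$. Hence

$$
U(\gamma)^{-1}-1=\xi(\mathsf n_\gamma)+O(\varepsilon^{5/4}). \tag{3.4}
$$

Define

$$
J_{xy}=\mathsf p(x,y)\mathsf E_{xy}\mathsf n_\gamma,\qquad Y(x)=\frac1{2\tau}\int\mathsf p(x,y)\,\mathsf E_{xy}\big[\xi(\mathsf n_\gamma)^*\xi(\mathsf n_\gamma)\big]\,\mathrm dy .
$$

The function $\mathsf n_\gamma$ differs from the winding function of the bridge closed by its own chord by that of a thin quadrilateral. The difference has $L^2$ norm at most $C\ell\sqrt{Nh}$. Lemma A.1, rescaled by $\ell$, therefore gives

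$$
|\mathsf p-\mathsf p'|\le Ch\ell^{-2},\qquad\mathbb EY(x)=\frac{g^2}2\Big(\frac1\pi\log\frac1h+c_0\Big)\mathrm{Cas}+O(N^Ch^\kappa). \tag{3.5}
$$

By the same lemma and Gaussian hypercontractivity, w.o.p.

$$
|\xi(J'_{xy})|\le N\ell^{-1},\qquad|\xi(J_{xy}-J'_{xy})|\le N^Ch^\kappa\ell^{-1},\qquad|Y(x)|\le N. \tag{3.6}
$$

These hold simultaneously in $x,y$, because only $\varepsilon^{-C}$ distinct variables occur.

Inserting (3.4) into (3.2) and using Cauchy–Schwarz, we obtain

$$
A_S(f)=\frac1{2\tau}\int_S\!\int\mathsf p\,|Df|^2+\frac1\tau\int_S\!\int\langle\xi(J_{xy})f(x),Df\rangle+\int_S\langle f,Yf\rangle+O(\varepsilon^{1/5})\mathcal E_S(f).
$$

The same formula holds for $A_S'$. By (3.5) and (3.6), the first two terms differ between the two lattices by at most $N^Ch^\kappa\mathcal E_S(f)$.

*Step 3: averaging the potential.* The variable $Y(x)$ is quadratic in $\xi$, has $L^2$ norm at most $Cn$, and depends only on $\xi$ within distance $3N\ell$ of $x$. Thus the average of $Y-\mathbb EY$ over $S$ has $L^2$ norm at most $CnN\ell/\sqrt\varepsilon$. By hypercontractivity, this average is at most $\varepsilon^{1/3}$ w.o.p.

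Let $\bar f$ be the average of $f$ over $S$. Dividing each segment in $S$ into $O(\sqrt\varepsilon/\ell)$ equal pieces gives the first inequality in

$$
\int_S|f-\bar f|^2\le C\varepsilon\ell^{-4}\iint_{x,y\in S,\ |x-y|\le\ell}|f(x)-f(y)|^2\le\varepsilon^{1/3}\mathcal E_S(f).
$$

The second uses $|f(x)-f(y)|\le|Df(x,y)|+Cb|f(y)|$. Replacing $f$ by $\bar f$, we find

$$
\Big|\int_S\langle f,(Y-\mathbb EY)f\rangle\Big|\le C(\varepsilon^{1/3}+N\varepsilon^{1/6})\,\mathcal E_S(f),
$$

and likewise for $Y'$. By (3.5), $\mathbb EY-\mathbb EY'=c_\varepsilon-c_{\varepsilon'}+O(N^Ch^\kappa)$. This proves (3.3).

*Step 4: coercivity.* For $|x-y|\le\ell$ we have $\mathsf p'(x,y)\ge\ell^{-2}/C$. Hence (3.4) and (3.6) give $|\mathsf E'_{xy}U(\gamma)^{-1}-1|\le CN\ell$ w.o.p. Jensen's inequality in (3.2) now shows that

$$
\ell^{-4}\iint_{|x-y|\le\ell}|Df|^2\le C\langle f,A'f\rangle+CN^2\|f\|^2 .
$$

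If $|x-y|\le2N\ell$, divide $[x,y]$ into $\lceil2N\rceil$ equal pieces with endpoints $x_i$. By (Y3), w.o.p. all triangles with vertices in $\Lambda'$ and diameter at most $3N\ell$ have holonomy within $N^2\ell$ of $1$. Thus

$$
|Df(x,y)|\le\sum_i|Df(x_i,x_{i+1})|+CN^3\ell|f(y)|.
$$

It follows that $\sum_S\mathcal E_S(f)\le N^C\langle f,(A'+1)f\rangle$.

We now sum (3.3) over $S$ and take $\zeta$ small. This gives

$$
\pm\big((A-c_\varepsilon)-(A'-c_{\varepsilon'})\big)\le\varepsilon^\kappa(A'+1)\le\varepsilon^\kappa(A'-c_{\varepsilon'}+a).
$$

The two resolvents therefore differ in norm by at most $2\varepsilon^\kappa$, and (3.1) completes the proof. ∎

### 3.2 The stabilising potential

Let $S_B(r)$ be the axis-parallel square of side $2r$ concentric with the block $B$. Choose a smooth partition of unity $\psi_B=\chi_B^2$, with $\chi_B$ smooth and supported in $S_B(1)$, that is covariant under the symmetries of $\mathbb Z^2$.

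Let $\lambda_B(r)$ be the lowest eigenvalue of $H_U-c_\varepsilon$ on fields supported in $S_B(r)$, and write $\lambda_-=\max(-\lambda,0)$. The IMS localisation formula gives $H_U\ge\sum_B\chi_BH_U\chi_B-C_0$ with $C_0$ universal. Define

$$
W=C_0+\sum_B\psi_B\int_1^2\lambda_B(r)_-\,\mathrm dr,\qquad H=H_U-c_\varepsilon+W,\qquad R_a=(H+a)^{-1}.
$$

Since $\lambda_B(r)_-$ is increasing in $r$, we have $H\ge0$. The function $W$ and its Lipschitz constant are bounded by $Cn$, so $H\le16\varepsilon^{-2}$. Moreover $W(x)$ is gauge invariant and depends only on bonds within sup-distance $3$ of $x$.

The Feynman–Kac formula gives the diamagnetic bound

$$
|e^{-tH}(x,y)|\le e^{Cnt}e^{t\Delta}(x,y), \tag{3.7}
$$

with the periodic heat kernel on the right. It holds path by path, and also for $H_U-c_\varepsilon$. Using $R_a\le R_1\le bR_b$ with $b=Cn+1$, we deduce the deterministic bound

$$
|R_a(x,x)|+\operatorname{Tr}R_a\le Cn^2\qquad(a\ge1). \tag{3.8}
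$$

**Proposition 3.2.** *The family $W$ is Cauchy in the supremum norm. The family $IR_aI^*$ is Cauchy in operator norm, uniformly in $a\ge1$.*

*Proof.* Work on the event of Proposition 3.1, with its exponent $\kappa\le1$. Put $b=\varepsilon^{-\kappa/4}$ and $s=b^{-1/4}$.

Suppose that $r\le3$ and $\lambda_B(r)<0$, and let $\phi$ be a normalised eigenvector. By Jensen's inequality, $\langle\phi,(H_U-c_\varepsilon+b)^{-1}\phi\rangle\ge(\lambda_B(r)+b)^{-1}$.

The vector $I'^*I\phi$ has norm at most one and is supported in $S_B(r+4\varepsilon)$. In its quadratic form, (3.7) allows us to replace the resolvent of $H'_U-c_{\varepsilon'}$ by the Dirichlet resolvent in $S_B(r+s)$, with error $O(e^{-s\sqrt b/C})$. Hence

$$
(\lambda'_B(r+s)+b)^{-1}\ge(\lambda_B(r)+b)^{-1}-C\varepsilon^\kappa .
$$

This gives $\lambda_B(r)_-\le\lambda'_B(r+s)_-+C\varepsilon^{\kappa/2}$. The same holds with the lattices exchanged. Integrating over $r$, we obtain $\|W-W'\|_\infty\le C(ns+\varepsilon^{\kappa/2})$.

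Next take $b=1+\|c_\varepsilon\|$. Write $\mathsf R=IR_1I^*$ and $\mathsf G=I(H_U-c_\varepsilon+b)^{-1}I^*$, and let $\mathsf V$ be multiplication by $W([\cdot])+1-b$. The resolvent identity gives

$$
\mathsf R-\mathsf R'=(1-\mathsf R\mathsf V)(\mathsf G-\mathsf G')(1-\mathsf V'\mathsf R')-\mathsf R(\mathsf V-\mathsf V')\mathsf R'.
$$

This is small because $\|\mathsf R\|\le1$ and $\|\mathsf V\|\le Cn$. The same identity, with $\mathsf V=\mathsf V'=a-1$, shows that $\|IR_aI^*-I'R_a'I'^*\|\le\|\mathsf R-\mathsf R'\|$. ∎

## 4 Estimates on the Green's function and the determinant

In this section we control two quantities that are not continuous in operator norm. For $a\ge1$ and a fixed block $B$, define

$$
\Gamma_a(x)=R_a(x,x)-\sigma_a,\qquad\mathcal D_a=-\int_a^\infty\langle\psi_B,\operatorname{tr}\Gamma_t\rangle\,\mathrm dt-d\,\sigma_a\langle\psi_B,W\rangle .
$$

Up to a deterministic constant, $\mathcal D_a$ equals $\operatorname{Tr}(\psi_B\log(H+a))-d\,\sigma_a\langle\psi_B,W\rangle$.

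**Proposition 4.1.** *The following hold uniformly in $a\ge1$.*

1. *The function $y\mapsto O(y)\Gamma_a([y])O(y)^{-1}$ is Cauchy in $L^1(T)$.*
2. *The variable $\mathcal D_a-\mathbb E\mathcal D_a$ is Cauchy. For every $\zeta>0$ it is bounded below by $-C_\zeta\varepsilon^{-\zeta}$.*

The proof comes at the end of the section.

### 4.1 Lattice gauge fixing

The next lemma follows the dyadic construction of [Che19, CS23].

**Lemma 4.2.** *Let $S$ be a lattice square of side $s=2^k\varepsilon\le1$, and let $N\ge1$. Suppose that each dyadic subsquare of side $t$ has holonomy within $Nt$ of $1$. If $Nn^2s$ is sufficiently small, there is a gauge in which $|U(e)-1|\le CNn\varepsilon$ for all bonds of $S$.*

*Proof.* We fix the gauge on the dyadic grids from coarse to fine. Let $\beta(t)$ be the maximum of $|\log U(e)|$ over the edges of the grid of mesh $t$. Making three sides of $S$ trivial gives $\beta(s)\le CNs$.

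To pass from $t$ to $t/2$, choose the gauge at the midpoint of each edge so that both halves carry half of its logarithm. Consider a square whose bottom, top, left and right sides, oriented rightwards or upwards, carry the logarithms $X_1,X_2,X_3,X_4$. The Baker–Campbell–Hausdorff formula gives

$$
X_1+X_4-X_2-X_3=O(Nt+\beta(t)^2).
$$

Choose the gauge at its centre so that the left inner horizontal edge carries $(X_1+X_2)/4$. Now use the analogous relations for the four subsquares. Up to the same error, the other inner horizontal edge carries $(X_1+X_2)/4$ and both inner vertical edges carry $(X_3+X_4)/4$. Thus

$$
\beta(t/2)\le\beta(t)/2+C(Nt+\beta(t)^2).
$$

By induction, $\beta(2^{-j}s)\le C'(j+1)N2^{-j}s$. Indeed, this bound and the smallness of $Nn^2s$ ensure that $\beta(t)^2\le Nt$ at each step. ∎

### 4.2 Large spectral parameter

**Lemma 4.3.** *Fix $\theta\in(0,1]$. Uniformly in $a\ge\varepsilon^{-\theta}$, the variables $\sup_x|\Gamma_a(x)|$ and $\mathcal D_a-\mathbb E\mathcal D_a$ are small, and $\mathbb E\mathcal D_a\le C\varepsilon^{-\theta}$.*

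*Proof.* Let $N=\varepsilon^{-\theta/100}$, and let $S_x$ be a lattice square centred at $x$ with side $s=2^k\varepsilon\asymp\varepsilon^{\theta/4}$. For $t\ge a$, let $G_t$, $G_t^U$ and $\tilde R_t$ be the Dirichlet resolvents of $-\Delta$, $H_U$ and $H$ on $S_x$.

By (3.7) and the exit time estimate for the walk, replacing $R_t(x,x)$ and $\sigma_t$ by $\tilde R_t(x,x)$ and $G_t(x,x)$ costs at most $Ct^{-3/2}\exp(-\varepsilon^{-\kappa})$. We omit these errors below.

By (Y3), w.o.p. Lemma 4.2 applies to every $S_x$. Put $N_1=Nn$. In the resulting gauge write $H_U+\Delta=\mathsf B_1+\mathsf B_2$, where $\mathsf B_1$ and $\mathsf B_2$ collect the skew and symmetric parts of the matrices $U(e)-1$.

The symmetric part of $U(e)-1$ is $-\frac12(U(e)-1)^*(U(e)-1)$, so $\|\mathsf B_2\|\le CN_1^2$. For a skew matrix $X$ we have $\langle\phi(y),X\phi(z)\rangle=\langle\phi(y),X(\phi(z)-\phi(y))\rangle$. Hence

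$$
|\langle\phi,\mathsf B_1\phi\rangle|\le CN_1\|\phi\|\|\nabla\phi\|,\qquad\|G_t^{1/2}\mathsf B_1G_t^{1/2}\|\le CN_1t^{-1/2}.
$$

By the Neumann series, both $G^U_t$ and $\tilde R_t$ have the form

$$
G_t^{1/2}\big(1+O(N_1t^{-1/2})\big)G_t^{1/2}. \tag{4.1}
$$

Therefore $|\Gamma_t(x)|\le CN_1t^{-1/2}\sigma_t$, which proves the first claim.

The entries of $G_t\mathsf B_1G_t$ are skew matrices, so this term does not contribute to the trace over $V$. Consequently

$$
b(x):=\int_a^\infty\operatorname{tr}(G^U_t-G_t)(x,x)\,\mathrm dt\quad\text{satisfies}\quad|b(x)|\le CN_1^2\int_a^\infty\frac{\sigma_t}t\,\mathrm dt\le CN_1^2n^2 .
$$

Next, $\tilde R_t=G^U_t-G^U_t(W-c_\varepsilon)\tilde R_t$. In the diagonal entry of the last term we replace both resolvents by $G_t$, using (4.1), and $W$ by $W(x)$, using its Lipschitz bound. The error is at most $CnN_1\sigma_tt^{-3/2}$. Since $\int_a^\infty G_t^2\,\mathrm dt=G_a$, the terms containing $W$ cancel in $\mathcal D_a$. We obtain, w.o.p.,

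$$
-\mathcal D_a=\langle\psi_B,b\rangle+\sigma_a\langle\psi_B,1\rangle\operatorname{tr}c_\varepsilon+O(n^2N_1\varepsilon^{\theta/2}). \tag{4.2}
$$

Together with the trivial bound $|\mathcal D_a|\le\varepsilon^{-3}$, this proves the last claim.

Finally, $b(x)$ is a gauge-invariant function of the bonds in $S_x$. Split $\langle\psi_B,b\rangle$ into $O(s^{-2})$ sums over squares of side $s$. Truncate each sum at $CN_1^2n^2s^2$, which w.o.p. changes nothing. Under the planar field, (Y3) divides these sums into a bounded number of independent families.

By Hoeffding's inequality, $\langle\psi_B,b\rangle$ is w.o.p. within $CNN_1^2n^2s\le\varepsilon^{\theta/8}$ of a constant. By (Y2) and (4.2), $\mathcal D_a-\mathbb E\mathcal D_a$ is small. ∎

*Proof of Proposition 4.1.* We use the same parameters for $\Lambda$ and $\Lambda'$. Fourier inversion gives

$$
\sigma_a-\sigma_b=\frac1{4\pi}\log\frac ba+O(n\varepsilon^2b)\qquad(1\le a\le b\le\varepsilon^{-1}). \tag{4.3}
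$$

For part 1, let $b=a\vee\varepsilon^{-\theta}$. By $R_a-R_b=(b-a)R_aR_b$ and (3.8),

$$
\|I(R_a-R_b)I^*-I'(R'_a-R'_b)I'^*\|_{\rm tr}\le Cn^2\varepsilon^{-\theta}\|IR_1I^*-I'R_1'I'^*\| .
$$

By Proposition 3.2, this is small if $\theta$ is small enough. The trace norm of a finite rank operator controls the $L^1$ norm of its diagonal. Since $\Gamma_b$ and $\Gamma_b'$ are small by Lemma 4.3, part 1 follows from (4.3).

For part 2, let $\kappa_1$ be the exponent obtained in part 1 and take $b=a\vee\varepsilon^{-\kappa_1/2}$. We have

$$
\mathcal D_a-\mathcal D_b=-\int_a^b\langle\psi_B,\operatorname{tr}\Gamma_t\rangle\,\mathrm dt-d(\sigma_a-\sigma_b)\langle\psi_B,W\rangle. \tag{4.4}
$$

The right-hand sides for $\Lambda$ and $\Lambda'$ differ by a small variable. Also $\mathcal D_b-\mathbb E\mathcal D_b$ is small on both lattices. This proves the Cauchy property.

For the lower bound take $b=a\vee\varepsilon^{-\zeta/2}$. By (3.7), $\operatorname{tr}\Gamma_t\le d(\sigma_{t-Cn}-\sigma_t)$ for $t\ge b$, up to a negligible periodisation error. Hence $\mathcal D_b\ge-Cn^2$. By (3.8) and (4.4), $|\mathcal D_a-\mathcal D_b|\le Cn^2\varepsilon^{-\zeta/2}$. By Lemma 4.3, $\mathbb E\mathcal D_b\le C_\zeta\varepsilon^{-\zeta/2}$. These three estimates give the bound. ∎

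## 5 Finite range representation of the measure

In this section we write $\mu_{\Lambda,T}$ as a perturbation of $\nu$ and estimate its local terms.

### 5.1 Approximate square roots

Write $\bar a=a\wedge\varepsilon^{-2}$.

**Lemma 5.1.** *For $a\ge1$ there is a real polynomial $k_a$ of degree at most $1/\varepsilon$ such that $K_a=k_a(H)$ and $E_a=(H+a)K_a^2-1$ satisfy*

$$
|E_a|\le C(H+\bar a)^{-4} \tag{5.1}
$$

*with $C$ universal. Uniformly in $a$, the family $IK_aI^*$ is Cauchy in operator norm and $IE_aI^*$ is Cauchy in trace norm.*

*Proof.* Let $s(u)=4\varepsilon^{-1}\sin(\varepsilon u/4)$ and $F(u)=(a+s(u)^2)^{-1/2}$. Let $\varphi$ be a real even Schwartz function whose Fourier transform equals one near zero and is supported in $[-\frac12,\frac12]$. Then $F*\varphi$ is an even trigonometric polynomial of degree at most $1/\varepsilon$ in the variable $\varepsilon u/2$. It can therefore be written as $k_a(s(u)^2)$.

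The function $F$ is holomorphic, and bounded by $2F(u)$, in the disc about $u$ of radius $(\bar a+s(u)^2)^{1/2}/C$. Hence

$$
|F^{(8)}(u)|\le CF(u)(\bar a+s(u)^2)^{-4}.
$$

Since $s$ is $1$-Lipschitz, shifting $u$ by $v$ changes the right-hand side by a factor at most $(1+|v|)^9$. All moments of $\varphi$ of positive order vanish, so Taylor's formula gives $|F*\varphi-F|\le CF(\bar a+s^2)^{-4}$. This proves (5.1).

Define $k_a^0$ in the same way with $s(u)=u$. Treating $\lambda\le1/\varepsilon$ and $\lambda>1/\varepsilon$ separately, we find $|k_a(\lambda)-k^0_a(\lambda)|\le C\sqrt\varepsilon$ on $[0,16\varepsilon^{-2}]$. Similarly, splitting at $\lambda+a=\varepsilon^{-1/4}$ and using (5.1), the function $(\lambda+a)k_a^2-1$ is within $C\varepsilon^{1/4}$ of $(\lambda+a)(k_a^0)^2-1$.

Let $f$ be either of the two limiting functions. Uniformly in $a$, it is Hölder continuous and bounded by $C(1+\lambda)^{-1/2}$. Thus $\tilde f(t)=f(1/t-1)$, with $\tilde f(0)=0$, is Hölder continuous on $[0,1]$, and $If(H)I^*=\tilde f(IR_1I^*)$.

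An $\alpha$-Hölder function with $\alpha<1$ satisfies $\|\tilde f(X)-\tilde f(Y)\|\le C\|X-Y\|^\alpha$ for self-adjoint $X,Y$ [AP10]. Proposition 3.2 now gives both Cauchy properties in operator norm.

For the trace norm we use

$$
\|X-Y\|_{\rm tr}\le\|X-Y\|^{1/2}\operatorname{Tr}|X-Y|^{1/2}\le\|X-Y\|^{1/2}\big(\operatorname{Tr}|X|^{1/2}+\operatorname{Tr}|Y|^{1/2}\big),
$$

where the second inequality is from [McC67]. By (5.1) and (3.8), $\operatorname{Tr}|E_a|^{1/2}\le Cn^2$. ∎

### 5.2 Change of variables

Assume that $m$ is large enough that $\|E_a\|\le\frac12$ for $a\ge m^2$. Write $K=K_{m^2}$ and $E=E_{m^2}$. Then $K$ is invertible, and from now on we set

$$
\phi=K\eta .
$$

The operator $K_a$ has range at most $1$, and $E_a$ has range at most $2+\varepsilon$. For a block $B$ define

$$
\begin{aligned}
\mathcal V_B&=\big\langle\psi_B,\ {:}P{:}(\phi)-\tfrac12W\,{:}|\phi|^2{:}\big\rangle,\\
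D_B&=\tfrac12\int_{m^2}^\infty\operatorname{Tr}(\psi_BHK_a^2)\frac{\mathrm da}a-\tfrac d2\,\sigma_{m^2}\langle\psi_B,W\rangle,\\
v_B&=\mathcal V_B+D_B-\mathbb ED_B+\tfrac12\langle\eta,\psi_BE\eta\rangle,\\
u_B&=v_B-\log\rho_{g^2}(U(\partial B)).
\end{aligned}
$$

A *chain* is a sequence $\mathbf B=(B_1,\dots,B_j)$ of blocks, $j\ge1$, in which consecutive centres are at sup-distance at most $4$. Put

$$
u_{\mathbf B}=\frac{(-1)^j}2\Big(\int_{m^2}^\infty\operatorname{Tr}(HK_a^2\,\psi_{B_1}E_a\cdots\psi_{B_j}E_a)\frac{\mathrm da}a+\frac1j\operatorname{Tr}(\psi_{B_1}E\cdots\psi_{B_j}E)\Big).
$$

A *term* $\alpha$ is a block or a chain. Its size $j(\alpha)$ is $1$ for a block and $j$ for a chain.

Let $B^+$ be the $21\times21$ square of blocks centred on $B$. The *support* $X_\alpha$ is the union of the sets $B^+$ over the blocks occurring in $\alpha$. It is connected, and $u_\alpha$ depends only on $(U,\eta)$ in $X_\alpha$. The variable

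$$
Z_B=\sup_{a\ge1}\bar a^2\|\psi_BE_a\|_{\rm tr}
$$

depends only on $U$ in $B^+$. Since $\|HK_a^2\|\le C\min(1,\varepsilon^{-2}/a)$, the bound (5.1) gives, on every torus,

$$
|u_{\mathbf B}|\le(Cm^{-4})^jZ_{B_1}. \tag{5.2}
$$

We take $m$ so large that these bounds sum to at most $Z_{B}$ over the chains starting at $B$.

**Lemma 5.2.** *On every torus, the law of $(U,\eta)$ under $\mu_{\Lambda,T}$ is proportional to $e^{-\mathcal U}\nu$, where $\mathcal U=\sum_\alpha u_\alpha$.*

*Proof.* Minus the exponent in (2.2) equals

$$
\tfrac12\|\eta\|^2+\tfrac12\langle\eta,E\eta\rangle+\sum_B\mathcal V_B-\tfrac d2\sigma_{m^2}\langle1,W\rangle .
$$

At fixed $U$, the Jacobian satisfies

$$
-\log|\det K|=\tfrac12\operatorname{Tr}\log(H+m^2)-\tfrac12\operatorname{Tr}\log(1+E).
$$

We expand the last logarithm in powers of $E$, and write

$$
\log(1+H/m^2)=\int_{m^2}^\infty HR_a\frac{\mathrm da}a=\sum_{j\ge0}\int_{m^2}^\infty HK_a^2(-E_a)^j\frac{\mathrm da}a .
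$$

Inserting $\sum_B\psi_B=1$ produces $D_B$ and $u_{\mathbf B}$. Finally, $\mathrm{YM}_T$ is proportional to $\prod_B\rho_{g^2}(U(\partial B))\,\nu$. ∎

### 5.3 Bounds on the local terms

**Lemma 5.3.** *Let $q>1$. Uniformly over $\|f\|_{L^q(T)}\le1$, where $f$ may depend on $U$, the family $\Theta_Q(f)$ is Cauchy and $\|\Theta_Q(f)\|_p\le C(pn)^C$. It is small if $Q(0)=0$ and $m^2\ge1/\varepsilon$.*

*For bounded $f$, the family $\Phi_x(f)$ is Cauchy and bounded in every $L^p$.*

*Proof.* Given $U$, the fields $I\phi$ and $I'\phi'$ are jointly Gaussian. Their covariance kernels $\mathsf C,\mathsf C'$ and cross-covariance $\mathsf C_\times$ are the kernels of $IK^2I^*$, $I'K'^2I'^*$ and $IKI^*I'K'I'^*$. By (3.8) and Cauchy–Schwarz, all three are bounded pointwise by $Cn^2$. Moreover,

$$
\|\mathsf C-\mathsf C_\times\|_{L^2(T^2)}\le(\operatorname{Tr}K^2)^{1/2}\,\|IKI^*-I'K'I'^*\|
$$

is small, and the same holds for $\mathsf C'-\mathsf C_\times$.

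Since $K^2=R_{m^2}+R_{m^2}E$, Proposition 4.1 and Lemma 5.1 show that $\mathsf S(y)=\mathsf C(y,y)-\sigma_{m^2}$ is Cauchy in $L^1(T)$. By interpolation with the pointwise bounds, all these differences are small in $L^r$ for every finite $r$.

By invariance, ${:}Q{:}(\phi([y]))={:}Q{:}(I\phi(y))$. Its Wiener chaos expansion given $U$ is

$$
\sum_k\big\langle Q_k(\mathsf S(y)),\,(I\phi(y))^{\diamond k}\big\rangle ,
$$

where $\diamond$ denotes the Wick tensor power and each $Q_k$ is a fixed tensor-valued polynomial.

Consider the $k$-th component of $\Theta_Q(f)-\Theta'_Q(f)$. By Wick's theorem, its conditional second moment is at most

$$
Cn^C\iint|f(y)f(z)|\big(|\mathsf C-\mathsf C_\times|(y,z)+|\mathsf C'-\mathsf C_\times|(y,z)+|\mathsf S-\mathsf S'|(y)\big)\,\mathrm dy\,\mathrm dz .
$$

Hölder's inequality and hypercontractivity give the Cauchy property. The pointwise bounds alone give the moment bound.

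If $m^2\ge1/\varepsilon$, then $\|\mathsf C\|^2_{L^2}\le Cn^2m^{-2}$, and $\mathsf S$ is small by Lemma 4.3 and (5.1). As $Q_0(0)=Q(0)$, every component is then small when $Q(0)=0$.

For $\Phi_x(f)$, we pair $IKI^*\eta_0$ with the kernel $f(y)U(x,[y])O(y)^{-1}$. This kernel differs from its primed version by the holonomy of a triangle of area $O(\varepsilon)$. The claim follows from (Y3), Lemma 5.1 and $\|K\|\le C$. ∎

The next lemma is a form of Nelson's argument [Nel66].

**Lemma 5.4.** *Let $X^\Lambda$ be real and Cauchy, with $X^\Lambda\ge-C_\zeta\varepsilon^{-\zeta}$ for all $\zeta>0$. Then $\sup_\Lambda\|e^{-X^\Lambda}\|_p<\infty$ for all $p$. If in addition $X^\Lambda$ is small whenever $m^2\ge1/\varepsilon$, then $\sup_\Lambda\|e^{-X^\Lambda}-1\|_p\to0$ as $m\to\infty$.*

*Proof.* Let $n_0=\lceil\log_2m\rceil$. Put $X_k=X^{\Lambda_k}$ for $n_0\le k\le n$, and $X_{n+1}=X^\Lambda$. Call $k$ *bad* if $|X_k-X_{k-1}|>2^{-\kappa k}$. For small $\kappa$, this has probability at most $C\exp(-2^{\kappa k})$.

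Let $j$ be the largest bad index, or $j=n_0$ if there is none. Then $X^\Lambda\ge X_j-C\ge-C2^{\kappa j/2}$. The series $\sum_j\exp(Cp2^{\kappa j/2}-2^{\kappa j})$ converges, which proves the first claim.

For the second claim put $X_{n_0-1}=0$, so that $n_0$ may also be bad. If no index is bad, then $|X^\Lambda|\le Cm^{-\kappa}$. The other cases contribute the tail of the series from $n_0$ onwards. ∎

**Proposition 5.5.** *Every $u_\alpha$ is Cauchy. Moreover, for each $p\ge1$, the following hold uniformly in $\Lambda$, $B$ and the torus.*

1. *$\mathbb Ee^{pZ_B}\le C_p$.*
2. *$\|e^{-v_B}-1\|_p\to0$ as $m\to\infty$.*
3. *$\|e^{-v_B}\|_p+\|v_B\|_p\le C_{p,m}$ for $m\ge m_1(p)$, where $m_1(p)$ does not depend on $P$.*

*Proof.* By (Y1), it suffices to prove the three bounds on the torus of side $128$. There $Z_B\le C\operatorname{Tr}R_1^2$ by (5.1). The variable $\operatorname{Tr}R_1^2$ does not depend on $m$, is at most $Cn^2$, and is Cauchy by (3.8) and Proposition 3.2. Lemma 5.4, applied to its negative, gives part 1.

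The variable $\mathcal V_B$ satisfies all the hypotheses of Lemma 5.4. Its Cauchy property and smallness follow from Lemma 5.3 and Proposition 3.2. Since $\sigma_{m^2}+W\le Cn$, our assumption on $P$ gives $\mathcal V_B\ge-Cn^C$.

The same hypotheses hold for $D_B-\mathbb ED_B$. Indeed, up to a constant,

$$
2D_B=\mathcal D_{m^2}+\int_{m^2}^\infty\operatorname{Tr}\big(\psi_BE_a(1-aR_a)\big)\frac{\mathrm da}a .
$$

The first term is covered by Proposition 4.1 and Lemma 4.3. The integral is bounded by $Cm^{-4}n^2$, and its part over $a>\varepsilon^{-\theta}$ is bounded by $C\varepsilon^{2\theta}n^2$. For small $\theta$, the remaining part is Cauchy by Proposition 3.2 and Lemma 5.1.

The same splitting, with $HK_a^2=1+E_a-aK_a^2$, shows that $u_{\mathbf B}$ is Cauchy.

Finally, $X=\langle\eta,\psi_BE\eta\rangle$ is Cauchy because $IEI^*$ is Cauchy in trace norm. If $4p\|E\|\le1$, Gaussian integration gives

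$$
\mathbb E[e^{p|X|}\mid U]\le\exp(2p\|\psi_BE\|_{\rm tr})\le\exp(2pm^{-4}Z_B).
$$

Parts 2 and 3 now follow from Lemma 5.4, part 1 and Hölder's inequality. ∎

## 6 Cluster expansion and the axioms

In this section we prove Theorem 2.1 and Corollary 2.2. For a union of blocks $X$, let $|X|$ be its area and $X^r$ its closed $r$-neighbourhood in the sup-distance, $r\in\mathbb N$. Let $\mu^{X,r}$ be the probability measure proportional to $\exp(-\sum_{X_\alpha\subset X^r}u_\alpha)\,\nu$.

**Proposition 6.1.** *For $m\ge m_0$, every function $F$ of $(U,\eta)$ in $X$ satisfies*

$$
|\mu_{\Lambda,T}(F)|+|\mu^{X,r}(F)|\le C^{|X|}\|F\|_2,\qquad|\mu_{\Lambda,T}(F)-\mu^{X,r}(F)|\le C^{|X|}e^{-r}\|F\|_2,
$$

*with $C$ universal.*

*Proof.* Colour the blocks with at most $43^2$ colours so that blocks of the same colour have disjoint sets $B^+$. Put $p_0=2\cdot43^2$. By Hölder's inequality and (Y1),

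$$
\Big\|\prod_BY_B\Big\|_2\le\prod_B\|Y_B\|_{p_0} \tag{6.1}
$$

whenever each $Y_B$ depends only on the fields in $B^+$.

Let $f_\alpha=e^{-u_\alpha}-1$. For a chain of size $j$, convexity gives $|f_{\mathbf B}|\le\delta^j\exp(\delta^{-j}|u_{\mathbf B}|)$. By (5.2), for large $m$ the sum of $\delta^{-j}|u_{\mathbf B}|$ over all chains starting at $B$ is at most $Z_B/m$.

By (2.3) and Proposition 5.5, the variable $Y_B=(1+|f_B|/\delta)e^{Z_B/m}$ satisfies $\|Y_B\|_{p_0}\le3$ for $m\ge m_0$. Group terms by their first block and apply (6.1). For every finite set $\mathcal S$ of terms, this gives

$$
\Big\|\prod_{\alpha\in\mathcal S}f_\alpha\Big\|_2\le(3\delta)^{j(\mathcal S)},\qquad j(\mathcal S)=\sum_{\alpha\in\mathcal S}j(\alpha). \tag{6.2}
$$

Let $X_{\mathcal S}$ be the union of the supports of the terms in $\mathcal S$. Call a non-empty $\mathcal S$ a *polymer* if $X_{\mathcal S}$ is connected, and give it the weight $w(\mathcal S)=\mathbb E\prod_{\alpha\in\mathcal S}f_\alpha$. By (Y1), expanding $\mathbb E\prod_\alpha(1+f_\alpha)$ gives the partition function of polymers with disjoint supports.

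We have $|X_\alpha|\le Cj(\alpha)$, and at most $C^j$ terms of size $j$ meet a given block. The usual spanning tree count therefore allows us to fix a universal $\delta$ such that

$$
\sum_{\text{polymers meeting }B}(3\delta)^{j(\mathcal S)}e^{3|X_{\mathcal S}|}\le1. \tag{6.3}
$$

This is the condition of the Kotecký–Preiss theorem [KP86], with its two size functions equal to $|X_{\mathcal S}|$ and $2|X_{\mathcal S}|$. That theorem writes the logarithm of the partition function of any collection of polymers as a sum of weights $\Psi(\mathcal C)$ over the clusters $\mathcal C$ in that collection. Writing $|\mathcal C|$ for the area covered by a cluster, it also gives

$$
\sum_{\mathcal C\text{ meeting }X}|\Psi(\mathcal C)|e^{2|\mathcal C|}\le|X| \tag{6.4}
$$

for every union of blocks $X$. Expanding the numerator as well, we obtain

$$
\mu_{\Lambda,T}(F)=\sum_{\mathcal S}\mathbb E\Big[F\prod_{\alpha\in\mathcal S}f_\alpha\Big]\exp\Big(-\sum_{\mathcal C\text{ meeting }X\cup X_{\mathcal S}}\Psi(\mathcal C)\Big). \tag{6.5}
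$$

Here $\mathcal S$ runs over the finite sets for which every component of $X_{\mathcal S}$ meets $X$. The same formula holds for $\mu^{X,r}$, with all terms restricted to $X^r$.

By (6.2) and (6.4), each summand is at most $\|F\|_2(3\delta)^{j(\mathcal S)}e^{|X|+|X_{\mathcal S}|}$. By (6.3), $\sum_{\mathcal S}(3\delta)^{j(\mathcal S)}e^{3|X_{\mathcal S}|}\le e^{|X|}$. This proves the first bound. It also shows that sets with $|X_{\mathcal S}|\ge r/2$ contribute at most $e^{2|X|-r}\|F\|_2$.

Every other set $\mathcal S$ occurs in both expansions. For such a set, the two exponents in (6.5) differ only by clusters with $|\mathcal C|\ge r/2$. By (6.4), they differ by at most $|X\cup X_{\mathcal S}|e^{-r}$. Summing over $\mathcal S$ gives the second bound. ∎

*Proof of Theorem 2.1.* *Convergence.* As a function of $(U,\eta)$, an element $F\in\mathcal A$ depends on a bounded union of blocks $X$ that does not depend on $\Lambda$. By Lemma 5.3, it converges in $L^2(\nu)$ on each sufficiently large fixed torus.

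By (Y1), $\mu^{X,r}(F)$ does not depend on $T$ once $T$ is large. Its numerator and denominator are series dominated by (6.2), and the denominator is at least $e^{-|X^r|}$ by (6.4).

Each product $\prod_{\alpha\in\mathcal S}f_\alpha$ converges in probability by Proposition 5.5 and is bounded in $L^2$. It therefore converges weakly in $L^2$. Hence $\mu^{X,r}(F)$ converges as $\varepsilon\to0$. Part 1 follows from Proposition 6.1 on letting $r\to\infty$.

*Clustering.* Let $X$ and $\tilde X$ be the sets associated with $F$ and $\tilde F_z$. For some $r\ge|z|/3-C_{F,\tilde F}$, the sets $X^r$ and $\tilde X^r$ are disjoint. Then (Y1) gives

$$
\mu^{X\cup\tilde X,r}(F\tilde F_z)=\mu^{X,r}(F)\,\mu^{\tilde X,r}(\tilde F_z).
$$

The norms $\|\tilde F_z\|_2$ are bounded uniformly in $z$, by Lemma 5.3 and invariance under $\mathbb Z^2$. Proposition 6.1 gives part 3 with $M=1/3$, that is, $M=1/(3L)$ in the original units.

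*Moments.* Summing the estimates of Lemma 5.3 over scales gives $\|\Theta_Q(f1_B)\|_p\le C_mp^C\|f\|_{L^q(B)}$. Decompose each $f_i$ over blocks, and apply Proposition 6.1 and Hölder's inequality with $p=2k$. This gives part 4.

*Euclidean invariance.* The definitions of Section 2.2 are covariant under isometries. Translations and complex conjugation preserve admissibility, so by part 1 they preserve $\langle\cdot\rangle$.

For $0\ne\beta\in\mathbb Z[i]$, the pair $\Lambda=(2^n\beta)^{-1}\mathbb Z[i]$, $T=\mathbb C/2^k\bar\beta\mathbb Z[i]$ is admissible. So is its image under multiplication by $\beta/\bar\beta$. Thus $\langle\cdot\rangle$ is invariant under a dense set of rotations.

It remains to show that $\langle\mathsf RF\rangle\to\langle F\rangle$ as an isometry $\mathsf R$ tends to the identity. By gauge invariance, $\mathsf RF$ is obtained from $F$ by replacing its variables with

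$$
U(x,\mathsf Rx)U(\mathsf Rx,\mathsf Ry)U(\mathsf Ry,y),\qquad U(x,\mathsf Rx)\Phi_{\mathsf Rx}(f\circ\mathsf R^{-1}),\qquad\Theta_Q(f\circ\mathsf R^{-1}).
$$

These differ from the original variables by holonomies of triangles of vanishing area and by a change of test function that vanishes in $L^2$. By (Y3) and Lemma 5.3, $\|\mathsf RF-F\|_2\to0$ uniformly in $\Lambda$. Proposition 6.1 gives the required continuity.

*Reflection positivity.* We use the standard argument for reflections through sites; compare [OSe78]. Take $\Lambda_n$, a torus of side $2^k$, and a graph symmetric under reflection in a coordinate axis. Condition on the variables that lie on the two fixed circles. By (2.1) and (2.2), the two halves are then independent and their laws are mirror images. Hence $\mu_{n,k}(\overline{\mathsf rF}F)\ge0$. This passes to the limit, and Euclidean invariance extends it to all lines. ∎

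*Proof of Corollary 2.2.* The reconstruction theorem [OS75] requires Euclidean invariance, symmetry, reflection positivity and clustering. It also requires a bound $C^k(k!)^C\prod_i|f_i|$ on the $k$-point function, for a fixed Schwartz norm $|\cdot|$. It produces a Wightman theory with a unique vacuum. All these hypotheses follow from Theorem 2.1.

Vectors given by compactly supported observables are dense. By part 3, their spectral measures for the Hamiltonian are supported in $[M,\infty)$ once the vacuum component is removed. Lorentz invariance then gives the statement on the mass spectrum.

For the last claim let $X=\Theta_{|\phi|^2}(\psi_B)$, and let $X_\infty$ be its limit under $\nu$ on a fixed torus. The proof of part 1 applies to bounded Lipschitz functions of $X$. Hence the law of $X$ under $\mu_{\Lambda,T}$ converges to a law $\vartheta$ with moments $\langle X^k\rangle$, and

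$$
\vartheta(\,\cdot\,)\le C\,\nu(X_\infty\in\cdot\,)^{1/2}.
$$

Since $X\ge-Cn$ and $X$ is Cauchy, we have $\vartheta((-\infty,-Cn])\le C\exp(-2^{\kappa n})$ for large $n$. So $\vartheta$ is not a non-degenerate Gaussian.

We next show that $\vartheta$ has no atoms. Let $K_\infty=\lim IKI^*$. Given $U$, the variable $X_\infty$ is a constant plus a second chaos with kernel $K_\infty\psi_BK_\infty$. It therefore suffices to prove that $\psi_BK_\infty\ne0$ almost surely.

On the event $\psi_BK_\infty=0$, the Borel–Cantelli lemma gives $\|\psi_BK\|\le\varepsilon^\kappa$ eventually along $\Lambda_n$. With $a=\varepsilon^{-\kappa/2}$, it follows that

$$
\operatorname{Tr}\psi_B(R_{m^2}-R_a)=(a-m^2)\operatorname{Tr}\big(\psi_BK^2(1+E)^{-1}R_a\big)\to0 .
$$

On the other hand, by Proposition 4.1 and Lemma 4.3, the left-hand side is almost surely $d(\sigma_{m^2}-\sigma_a)\langle\psi_B,1\rangle+O(1)$. This diverges by (4.3). The event is therefore null.

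Now suppose that the field were constant or generalised free. Its cumulants of order $k\ge3$ would vanish on test functions with pairwise disjoint supports. Decompose $\psi_B$ by a smooth partition of unity at scale $r$. Only $O(r^{-2(k-1)})$ tuples contribute to the $k$-th cumulant of $X$, and each is $O(r^{2k/q})$ by part 4 of Theorem 2.1.

Taking $q<k/(k-1)$ and $r\to0$ shows that this cumulant vanishes. Thus $\vartheta$ would be Gaussian or a point mass, and we have excluded both. ∎

## 7 Arbitrary couplings and confinement

In this section we prove Theorem 2.3. We first change the mass and the Wick ordering in (2.2) so that $m$ becomes a fixed number for which Section 5.2 applies and $m\ge m_1(p_0)$. This is possible because neither requirement involves $P$.

The change affects only the lower order coefficients of $P$ and of the polynomials $Q$. By Fourier inversion, as in (4.3), the new coefficients converge at rate $O(\varepsilon)$. The proofs of Section 5 are therefore unaffected.

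By (5.2), (6.1) and Proposition 5.5,

$$
\|e^{-\mathcal U}\|_2\le C^{|T|},\qquad\mathbb E|\mathcal U|\le C|T|. \tag{7.1}
$$

Jensen's inequality then gives $\mathbb Ee^{-\mathcal U}\ge C^{-|T|}$.

**Lemma 7.1.** *Tile $T$ by squares of side $s\ge32$, where $s$ is a power of two smaller than $2^k$. If $F_i\ge0$ are functions of $(U,\phi)$ in distinct closed tiles, then*

$$
\mu_{n,k}\Big(\prod_iF_i\Big)\le\prod_iC^{s^2}\|F_i\|_8 .
$$

*Proof.* The measure is reflection positive across all lines of the tiling. The chessboard estimate [FILS78] bounds the left-hand side by $\prod_i\mu_{n,k}(\hat F_i)^{s^2/|T|}$, where $\hat F_i$ is the product of the reflected copies of $F_i$ over all tiles.

Under $\nu$, these copies fall into four independent families, because $K$ is local. Thus $\|\hat F_i\|_2\le\|F_i\|_8^{|T|/s^2}$. Now apply Cauchy–Schwarz and (7.1). ∎

Let $z$ be as in part 2 of the theorem. The central elements acting trivially on $V$ form a compact Abelian Lie group, in which torsion elements are dense. We may thus assume that $z$ generates a finite group $\mathsf Z$. By Schur's lemma, $\pi$ acts on $\mathsf Z$ by a non-trivial character.

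Let $D$ be a tile of side $32$. Let $\mathcal Z_D$ be the integral of the weight in (2.1)–(2.2) over the variables in the interior of $D$. It is a positive function of $(U,\phi)$ on $\partial D$. For $t\in\mathsf Z$, define $\mathcal Z^t_D$ by replacing $U(\partial\mathsf f)$ with $tU(\partial\mathsf f)$ for one plaquette $\mathsf f\subset D$.

The Higgs action is unchanged when edge variables are multiplied by elements of $\mathsf Z$. Hence $\mathcal Z_D^t$ does not depend on $\mathsf f$. For the same reason, multiplying the boundary edges by elements of $\mathsf Z$ with oriented product $t$ turns $\mathcal Z_D$ into $\mathcal Z_D^t$.

**Lemma 7.2.** *Uniformly in large $n$ and $k$, we have $\mathbb E|\log(\mathcal Z_D^t/\mathcal Z_D)|\le C$.*

*Proof.* By (Y1) we may take $T$ of side $128$. Put $\mathsf f$ in a block $B_0$ at the centre of $D$. Define $\nu^t$ and $\mathcal U^t$ by inserting $t$ in the heat kernel factors of $\mathsf f$ and $B_0$ in the definitions of $\nu$ and $\mathcal U$. The proof of Lemma 5.2 represents the twisted weight as $e^{-\mathcal U^t}\nu^t$, with the same constant factor as the untwisted one.

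The measure $\nu^t$ has the independence property in (Y1), and it agrees with $\nu$ outside the interior of $B_0$. Multiplying the edges that cross a dual path by $t^{\pm1}$ moves the twist to any other block, and leaves every $v_B$ and $Z_B$ unchanged. Each of these variables therefore has the same law under $\nu^t$ as under $\nu$. So (7.1) also holds for the twisted model.

Let $\mathcal G$ be generated by $(U,\phi)$ outside the interior of $D$. These variables do not depend on the edges inside $B_0$, so $\nu$ and $\nu^t$ agree on $\mathcal G$. Comparing the two marginal densities gives

$$
\frac{\mathcal Z^t_D}{\mathcal Z_D}=\frac{\mathbb E^t[e^{-\mathcal U^t}\mid\mathcal G]}{\mathbb E[e^{-\mathcal U}\mid\mathcal G]} .
$$

By Jensen's inequality, $|\log\mathbb E[e^{-\mathcal U}\mid\mathcal G]|\le\mathbb E[e^{-\mathcal U}+|\mathcal U|\mid\mathcal G]$. The numerator satisfies the analogous bound, and (7.1) concludes the proof. ∎

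*Proof of Theorem 2.3.* The bound in part 1 follows from Lemmas 7.1 and 5.3, using a single tile that contains the support of $F$. Reflection positivity and invariance under dyadic translations pass to limit points. The continuity argument of Section 6, with Lemma 7.1 in place of Proposition 6.1, gives invariance under all translations.

For part 2, call a tile $D$ of side $32$ *bad* if $\max_t\mathcal Z_D^t>A\min_t\mathcal Z_D^t$. By Lemma 7.2, this has $\nu$-probability at most $C/\log A$. By Lemma 7.1, we can fix $A$ so that any $j$ given tiles are all bad with $\mu_{n,k}$-probability at most $4^{-j}$.

Orient $\gamma$ counter-clockwise. Let $D_1,\dots,D_l$ be the tiles lying strictly inside $\gamma$, and choose distinct tiles $\tilde D_1,\dots,\tilde D_l$ strictly outside it. Add $\gamma$ to the graph and integrate out the interiors of these $2l$ tiles.

For each $i$, join $\tilde D_i$ to $D_i$ by a dual path. For $t\in\mathsf Z$, multiply the edges it crosses by $t^{\pm1}$, according to orientation. This change of variables has only two effects:

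- it turns $\mathcal Z_{D_i}\mathcal Z_{\tilde D_i}$ into $w_i(t):=\mathcal Z_{D_i}^t\mathcal Z_{\tilde D_i}^{t^{-1}}$;
- it multiplies $U(\gamma)$ by $t$.

Averaging over $\mathsf Z^l$, we obtain

$$
\big|\mu_{n,k}(\operatorname{Tr}\pi(U(\gamma)))\big|\le\dim\pi\cdot\mu_{n,k}\Big(\prod_ir_i\Big),\qquad r_i=\frac{|\sum_t\pi(t)w_i(t)|}{\sum_tw_i(t)}\le1 .
$$

Here we used that each $r_i$ is invariant under these changes of variables.

Since $\sum_t\pi(t)=0$, we have $r_i\le1-A^{-2}$ if neither $D_i$ nor $\tilde D_i$ is bad. Hence

$$
r_i\le1-A^{-2}+A^{-2}\big(1_{D_i\text{ bad}}+1_{\tilde D_i\text{ bad}}\big).
$$

Expanding the product gives $\mu_{n,k}(\prod_ir_i)\le(1-A^{-2}/2)^l$. Finally, $l\ge32^{-2}\operatorname{Area}(\gamma)-C(1+\operatorname{Length}(\gamma))$. ∎

## Appendix A Winding numbers of random walks

Let $\omega$ be the walk generated by $\Delta$ on a square lattice of mesh $h\le\frac14$, run for unit time. Let $\mathsf p_t$ be its transition density. Let $\mathsf n$ be the winding number function of $\omega$ closed by its chord, and set $J_{xy}=\mathsf p_1(y-x)\mathsf E_{xy}\mathsf n$.

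**Lemma A.1.** *Consider a second square lattice, in any position, with mesh in $[h/2,2h]$. Let $x',y'$ be points of it with $|x-x'|+|y-y'|\le8h$. Then*

$$
|\mathsf p_1(y-x)-\mathsf p_1'(y'-x')|\le Ch,\qquad\|J_{xy}\|_{L^2}\le C,\qquad\|J_{xy}-J'_{x'y'}\|_{L^2}\le Ch^\kappa. \tag{A.1}
$$

*Moreover, for a universal constant $c_0$, the unconditioned walk satisfies*

$$
\mathsf E\|\mathsf n\|_{L^2}^2=\frac1\pi\log\frac1h+c_0+O(h^\kappa). \tag{A.2}
$$

*Proof.* Let $\bar{\mathsf p}_t$ be the continuum heat kernel. For $j=0,1$ and $t\le1$, Fourier inversion gives the standard bounds

$$
|\nabla^j\mathsf p_t(z)|\le\frac{Ce^{-c|z|/(\sqrt t+h)}}{(\sqrt t+h)^{2+j}},\qquad|\nabla^j\mathsf p_t-\nabla^j\bar{\mathsf p}_t|\le Cht^{-(3+j)/2}. \tag{A.3}
$$

These imply the first estimate in (A.1).

*Step 1: the mean current.* Up to a rotation by $\pi/2$, the gradient of a winding function is the tangent measure of the loop. Thus $\nabla J_{xy}$ is carried by the chord, with weight $\mathsf p_1(y-x)$, and by the bonds $(z,\tilde z)$, with weights

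$$
\mathsf j(z,\tilde z)=\int_0^1\big[\mathsf p_t(z-x)\mathsf p_{1-t}(y-\tilde z)-\mathsf p_t(\tilde z-x)\mathsf p_{1-t}(y-z)\big]\,\mathrm dt .
$$

By (A.3),

$$
|\mathsf j(z,\tilde z)|\le Ch\sum_{v\in\{x,y\}}\frac{e^{-c|z-v|}}{|z-v|+h}.
$$

Hence $\nabla J_{xy}$ has total variation at most $C$, and the Sobolev inequality gives $\|J_{xy}\|_{L^2}\le C$.

A bond at $z$ subtends an angle at most $Ch/(|z-u|+h)$ at a point $u$. Summing these angles against $|\mathsf j|$ gives $\|J_{xy}\|_\infty\le C\log(1/h)$. For a smooth mollifier $\varphi_r$ at scale $r$, it follows that

$$
\|J_{xy}-J_{xy}*\varphi_r\|_{L^2}^2\le Cr\log(1/h). \tag{A.4}
$$

Now test $\nabla(J_{xy}-J'_{x'y'})$ against a vector field of unit $C^1$ norm. The chords contribute $O(\sqrt h)$. Times within $t_0$ of $0$ or $1$ contribute $O(\sqrt{t_0})$. For the other times, (A.3) shows that both sums over bonds are within $Cht_0^{-C}$ of the same continuum integral. Choosing $t_0$ as a small power of $h$ bounds the total by $Ch^\kappa$.

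The Sobolev inequality then yields $\|(J_{xy}-J'_{x'y'})*\varphi_r\|_{L^2}\le Ch^\kappa/r$. Together with (A.4) and the choice $r=h^{\kappa/2}$, this proves (A.1).

*Step 2: a martingale decomposition.* Start the walk at $0$, and let $R=h^{-\theta}$ with $\theta>0$ small. In the rest of the proof, norms are taken in $L^2(\{|u|\le R\})$. The walk leaves this disc with probability $O(e^{-cR})$, so the restriction has a negligible effect.

Let $\alpha_u(e)$ be the signed angle subtended at $u$ by a segment $e$, divided by $2\pi$. Put $b_y(u)=\alpha_u([y,0])$.

Let $\mathsf G$ be the fundamental solution of minus the graph Laplacian on the dual lattice. It satisfies the classical expansion $\mathsf G(z)=-\frac1{2\pi}\log|z/h|+c+O(h^2|z|^{-2})$. Place its pole in the plaquette containing $u$, and let $\beta_u(e)$ be its value to the left of the bond $e$ minus its value to the right.

The form $\beta_u$ has zero divergence, and it has the same circulation as $\alpha_u$ around every plaquette. For bonds at $z$, we also have $|\alpha_u-\beta_u|\le Ch^2(|z-u|+h)^{-2}$. Hence $\alpha_u-\beta_u$ is the gradient of a function $\chi_u$ with $|\chi_u(z)|\le Ch/(|z-u|+h)$. It follows that

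$$
\mathsf n(u)=\mathsf M(u)+\chi_u(\omega_1)-\chi_u(0)+b_{\omega_1}(u),
$$

where $\mathsf M(u)$, the sum of $\beta_u$ over the jumps, is the final value of a martingale. The terms containing $\chi$ have norm $O(h\sqrt{\log(1/h)})$.

*Step 3: the second moment.* The martingale isometry and the expansion of $\mathsf G$ give

$$
\mathsf E\|\mathsf M\|^2=\int_0^1\mathsf E\int_{|u|\le R}h^{-2}\sum_{e\ni\omega_t}\beta_u(e)^2\,\mathrm du\,\mathrm dt=\frac1\pi\log\frac Rh+c_1+O(R^{-1}).
$$

By scaling and the decay of $b_y$, for $|y|\le R/2$ we have

$$
\|b_y\|^2=\frac{|y|^2}{4\pi}\log\frac R{|y|}+c_2|y|^2+O(|y|^3/R).
$$

Since $\mathsf E|\omega_1|^2=4$, this and (A.3) give $\mathsf E\|b_{\omega_1}\|^2=\pi^{-1}\log R+c_3+O(h^\kappa)$.

Finally, $\mathsf E\langle\mathsf n,b_{\omega_1}\rangle=h^2\sum_y\langle J_{0y},b_y\rangle$ does not depend on the cutoff, up to a negligible error. By (A.1), its values for two meshes within a factor of two differ by $O(R^Ch^\kappa)$. For small $\theta$, it therefore equals $c_4+O(h^\kappa)$.

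Substitute these three estimates into

$$
\|\mathsf n\|^2=\|\mathsf n-b_{\omega_1}\|^2+2\langle\mathsf n,b_{\omega_1}\rangle-\|b_{\omega_1}\|^2 .
$$

The terms in $\log R$ cancel, and (A.2) follows. ∎

## Appendix B Symbolic index

| Symbol | Meaning | Section |
|---|---|---|
| $H_U$, $c_\varepsilon$ | Covariant Laplacian and mass counterterm | 2.2 |
| $\mathcal A$, $\Theta_Q$, $\Phi_x$ | Observables | 2.2 |
| $\nu$, $\eta$ | Reference measure and lattice white noise | 2.4, 2.5 |
| $\Lambda'$, $I$ | Parent lattice and embedding into $L^2$ | 2.5 |
| $W$, $H$, $R_a$ | Stabilising potential, operator and resolvent | 3.2 |
| $\Gamma_a$, $\mathcal D_a$ | Renormalised diagonal and local determinant | 4 |
| $K_a$, $E_a$ | Finite range square root and its error | 5.1 |
| $u_\alpha$, $v_B$, $Z_B$ | Local terms and their bounds | 5.2 |
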